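\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\e}{\epsilon}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\Vol}{\mathrm{Vol}}
\begin{document}
\title[Critical metrics without symmetry]{Critical metrics on connected sums of arbitrarily many Einstein four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct critical metrics of $\int|W|^2+t\int R^2$ on connected sums of any number of Einstein four-manifolds, for every sufficiently small $t\neq0$. The factors are assumed to be Bach-rigid, to have scalar curvature of the same sign, and to satisfy a nonvanishing condition on their Weyl tensors. No symmetry is required. In particular, $p\CP^2\#q\overline{\CP}^2$ carries such metrics, of positive scalar curvature, for all $p,q\geq1$. We also prove a version without symmetry of the one-bubble gluing theorem of Gursky and Viaclovsky.
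\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An Einstein metric on a closed four-manifold is a critical point of each of the functionals
\begin{align}
\mathcal B_t[g]=\mathcal W[g]+t\int R^2\,dV,\qquad \mathcal W[g]=\int|W|^2\,dV.
\end{align}
Here $W$ is the Weyl tensor, with the tensor norm, and $R$ is the scalar curvature. Critical points of $\mathcal B_t$ are called \emph{$B^t$-flat}. At a metric of constant scalar curvature, the gradient of $\mathcal B_t$ is
\begin{align}\label{Bt}
B^t=B-2tR\,E,
\end{align}
where the Bach tensor $B$ is the gradient of $\mathcal W$, and $E$ is the traceless Ricci tensor.

Gursky and Viaclovsky \cite{GV16} asked whether Einstein manifolds can be glued to produce $B^t$-flat metrics. Their main theorem \cite[Theorem 1.2]{GV16} does this for a finite list of connected sums of $\CP^2$, $S^2\times S^2$ and quotients of the latter. Up to four identical small bubbles are attached at fixed points of a torus action, and the resulting metric is $B^t$-flat for some $t$ near a number $t_0$ determined by the factors. Their argument does not decide whether more than one value of $t$ near $t_0$ occurs. In this paper we allow any number of different factors, use no symmetry, and solve the equation for every $t$ in a punctured interval.

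Call an Einstein metric \emph{$B^t$-rigid} if no nonzero transverse-traceless tensor lies in the kernel of the linearized gradient of $\mathcal B_t$, and \emph{Bach-rigid} if this holds for $t=0$. By \cite{GV15} (see \cite[Theorems 4.2 and 4.3]{GV16}), the Fubini-Study metric is $B^t$-rigid for $t<1$, and the Einstein product metric on $S^2\times S^2$ is $B^t$-rigid for $t<2/3$, $t\ne-1/3$. Rigidity passes to quotients. We use the following condition on a collection of connected Riemannian four-manifolds.
\begin{itemize}
\item[(W)] None of them is locally conformally flat. Moreover, either one of them is non-orientable, or they are all oriented and are neither all self-dual nor all anti-self-dual.
\end{itemize}

\begin{theorem}\label{main}
Let $(M_i,g_i)$, $1\le i\le n$, $n\geq 2$, be closed Bach-rigid Einstein four-manifolds satisfying \textup{(W)}, with scalar curvatures all positive or all negative. Let $k\ge0$. Then there is $t_*>0$ such that, for every $t$ with $0<|t|<t_*$, the manifold
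\[
M_1\#\cdots\#M_n\#k(S^1\times S^3)
\]
carries a $B^t$-flat metric of constant scalar curvature of that same sign. This metric is neither Einstein nor Bach-flat.
\end{theorem}

\subsection{The gluing procedure}
We keep all factors at their original size, normalized to a common scalar curvature $R_0$, and join them by small Schwarzschild necks. To leading order, a neck of radius $\lambda$ changes $\mathcal B_t$ by
\begin{align}\label{heur}
-\tfrac{2}{3}\pi^2w\lambda^4-96\pi^2tR_0\lambda^2,
\end{align}
where $w$ is the inner product of the Weyl tensors at the two base points, in the frames used for gluing. For a bubble, the two terms have the same order in $\lambda$, and this fixes $t$. In \eqref{heur} the orders differ, so each neck can balance on its own, at $\lambda^2=-72tR_0/w$. The base points and frames are then found by extremizing $w$. Different necks may prefer the same base point, but we show that the next term of the expansion keeps them apart.

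\subsection{Positive scalar curvature}
In the positive case, the connected sums not covered by (W) can also be treated.

\begin{theorem}\label{pos}
Every connected sum of closed Bach-rigid Einstein four-manifolds of positive scalar curvature and copies of $\RP^4$ carries a $B^t$-flat metric of constant positive scalar curvature for some $t$. Unless the sum is $n\CP^2$, $n\overline{\CP}^2$ or $n\RP^4$ with $n\ge2$, every $t<0$ sufficiently close to $0$ occurs.
\end{theorem}

In the exceptional cases the metrics are known ones, with $t=0$.

\begin{corollary}\label{cor}
For all $p,q\geq1$ and $n\geq2$, the manifolds $p\CP^2\#q\overline{\CP}^2$ and $n(S^2\times S^2)$ carry non-Einstein $B^t$-flat metrics of positive scalar curvature for all sufficiently small $t\neq0$. Every closed simply-connected four-manifold of positive scalar curvature is homeomorphic to one carrying a $B^t$-flat metric of positive scalar curvature for some $t$.
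\end{corollary}

For $q>5p+4$ these manifolds have no Einstein metric, by the Hitchin-Thorpe inequality. Theorem \ref{main} also applies to every non-simply-connected manifold in the tables of \cite{GV16}.

\subsection{One bubble without symmetry}
The same analysis works in the regime of \cite{GV16}. Let $(Y,g_Y)$ have positive scalar curvature, and let $G$ be the Green's function of the conformal Laplacian $L=-6\Delta+R$ with $G\sim d(\cdot,y_0)^{-2}$. Let $m(y_0)$ be the mass of $G^2g_Y$, normalized as $(2\pi^2)^{-1}\lim\oint(\partial_ig_{ij}-\partial_jg_{ii})\nu^j$. It is positive unless $Y$ is conformal to the round sphere \cite{LP}.

\begin{theorem}\label{bubble}
Let $(Z,g_Z)$ and $(Y,g_Y)$ be closed Einstein four-manifolds satisfying \textup{(W)}, with $R(g_Z)\ne0$, $R(g_Y)>0$ and $g_Y$ Bach-rigid. Let $t_0$ be the maximum or the minimum of
\[
\tau=-\frac{\langle W(z_0),W(y_0)\rangle}{6R(g_Z)\,m(y_0)}
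\]
over all base points $z_0,y_0$ and all isometries $T_{z_0}Z\to T_{y_0}Y$, taken orientation-reversing if both factors are oriented. If $g_Z$ is $B^{t_0}$-rigid, then every neighborhood of $t_0$ contains a $t$ for which $Z\#Y$ carries a non-Einstein $B^t$-flat metric.
\end{theorem}

The maximum is positive and the minimum is negative. For $\CP^2\#\overline{\CP}^2$ they are $1/6$ and $-1/3$, the second being the value in \cite{GV16}.

\subsection{Remarks}
The interaction $w$ was found in \cite{GV16} as a term of the Kuranishi map. Our approximate conformal structure is a cut-off version of the refined metric used there, which is based on an idea of Biquard. Malchiodi and Malizia \cite{MM} computed the effect of $w$ on the Weyl energy, and used the oriented form of (W) to give it a sign. Constant scalar curvature metrics with Schwarzschild necks were constructed by Joyce \cite{Joy}. We reprove the expansions that we need, since they must be uniform as base points approach each other.

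Other sources of $B^t$-flat metrics on connected sums are self-dual geometry for $t=0$ \cite{LeB,Tau}, and constant scalar curvature K\"ahler geometry for $t=-1/3$ \cite{AP}. Positive Einstein metrics have recently been found on $n(S^2\times S^2)$ and on many non-spin connected sums; see \cite{Ozu,CS,LL} and the references there. These are necessarily confined to the Hitchin-Thorpe range.

We do not remove the rigidity hypothesis, and the examples for which we verify it all have positive scalar curvature. The number $t_*$ depends on the factors and on $k$. For $n\CP^2$ we have $w\equiv0$, and our method gives no solution with $t\neq0$.

\section{The building blocks}

We regard traceless symmetric tensors $h$ as endomorphisms. We write $\delta$ for the divergence, $\K V$ for the traceless part of the Lie derivative of the metric along $V$, and $W'$ for the linearization of the $(1,3)$ Weyl tensor. The operator
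\[
\mathcal Dh=(W'h,\nabla\delta h)
\]
has injective symbol. Indeed, if $h\xi=0$, then the symbol of $W'$ applied to $h$ and contracted twice with $\xi$ is $\pm\frac14|\xi|^4h$. Fix a smooth cutoff $0\le\chi\le1$ which is $1$ on $[0,1]$, positive on $[0,2)$, and $0$ on $[2,\infty)$. The Euclidean metric is $g_E$, and $\iota(y)=-y/|y|^2$.

\subsection{The Einstein factors}
Let $(M,g)$ be a closed, possibly disconnected, Bach-rigid Einstein four-manifold with constant scalar curvature $R_0\neq0$. Assume that no component is a round sphere. By the Lichnerowicz-Obata theorem, $-6\Delta-2R_0$ is then invertible. Let $\mathfrak k$ be the space of conformal Killing fields of $g$, identified with $1$-forms.

A \emph{gluing pattern} consists of a finite set of indices $a$, an involution $a\mapsto\bar a$, and a connected component $\mathcal F_a$ of the orthonormal frame bundle of $M$ for each $a$. Fixed points of the involution are allowed. Given frames $\phi_a\in\mathcal F_a$ at distinct points $x_a$, and small numbers $\lambda_a=\lambda_{\bar a}>0$, put
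\[
\psi_a(y)=\exp_{x_a}(\lambda_a\phi_ay).
\]
Form a closed manifold $X$ by removing the sets $\psi_a\{|y|\le1/2\}$ and identifying $\psi_a(y)$ with $\psi_{\bar a}(\iota y)$ for $1/2<|y|<2$. An index with $a=\bar a$ contributes a summand $\RP^4$. Let $W_a$ be the Weyl tensor of $g$ in the frame $\phi_a$, and put $w_a=\langle W_a,W_{\bar a}\rangle$. This is a function on $\prod_a\mathcal F_a$. Theorems \ref{main} and \ref{pos} will follow from the next result.

\begin{theorem}\label{general}
Let $\sigma=\pm1$, and suppose that $\mu_a=\max\sigma w_a>0$ for all $a$. If $-\sigma tR_0$ is positive and sufficiently small, then $X$ carries a non-Einstein $B^t$-flat metric $\hat g$ of scalar curvature $R_0$. As $t\to0$, we have $\lambda_a^2=(72+o(1))|tR_0|/\mu_a$, and $\lambda_a^{-2}\psi_a^*\hat g\to(1+|y|^{-2})^2g_E$ in $C^2_{loc}$.
\end{theorem}

\subsection{The necks}
Let $N$ be obtained from one copy of $\{|y|>1/2\}$ for each $a$ by the same identifications. Each component of $N$ is $\RR^4\setminus\{0\}$ or its quotient by $\iota$. Choose a positive radial function $\omega$ with $\omega=1$ for $|y|\ge2$ and $\omega(\iota y)=|y|^2\omega(y)$. Then $g_N=\omega^2g_E$ is a metric on $N$ with one Euclidean end for each $a$.

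Let $N_j$ be the union of the sets $\{1\le|y|\le j\}$, which we also view as a subset of $X$. Put $\zeta=1-\chi(|y|/2)$, extended by $1$ outside $N_4$.

Let $\mathfrak p$ be the space of tuples $\vv=(V_a)$ of vector fields
\[
V_a=b_a+A_ay+c_ay,\qquad b_a\in\RR^4,\quad A_a\in\mathfrak{so}(4),\quad c_a=c_{\bar a}\in\RR.
\]
A vector field $V$ on $N$ is \emph{asymptotic to} $\vv$ if $V=V_a+O(|y|^{-2})$ on each end, with the corresponding decay of derivatives. Define
\[
\mathcal Z=\{z:\ W'z=0,\ \delta z=0,\ z=O(|y|^{-2})\},
\]
and define $\Pi h\in\mathcal Z^*$ by $(\Pi h)(z)=\int_N(1-\zeta)\,\mathrm{tr}(hz)\,dV_N$.

\begin{lemma}\label{neck}
The space $\mathcal Z$ is finite-dimensional, and $\Pi:\mathcal Z\to\mathcal Z^*$ is bijective. Given $c\in\mathcal Z^*$ and a $1$-form $\beta\in H^1$ supported in $N_4$, there is $V\in H^3_{loc}$, asymptotic to an element of $\mathfrak p$, with
\[
\delta\K V=\beta,\qquad\Pi\K V=c.
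\]
It depends linearly and boundedly on $(\beta,c)$.
\end{lemma}

\begin{proof}
Lift $z\in\mathcal Z$ to the simply-connected space $(\RR^4\setminus\{0\},g_E)$. Since $W'z=0$, the Bianchi identity shows that the linearized Schouten tensor is a Codazzi tensor, hence a Hessian. After adding a pure trace term, $z$ therefore has zero linearized curvature, and so is a Lie derivative of $g_E$. Thus $z=\K V$. On a quotient component we average $V$ over $\iota$.

The third derivatives of $V$ are linear combinations of second derivatives of $\K V$. Hence $V=V_a+O(|y|^{-1})$ on each end, where $V_a$ is a polynomial of degree at most two. It is conformal Killing, because $z$ decays. The remainder is annihilated by the constant coefficient elliptic operator $\delta\K$, whose fundamental solution has degree $-2$. So the remainder is $O(|y|^{-2})$.

Now $\iota_*$ exchanges the constant and quadratic conformal Killing fields, and changes the sign of the dilation field. By subtracting a conformal Killing field of $N$, we can therefore arrange that $(V_a)\in\mathfrak p$. If all $V_a$ vanish, integration by parts gives $\K V=0$. Thus $\dim\mathcal Z\le\dim\mathfrak p$. If $\Pi z=0$, then $z$ vanishes on $N_4$. It is analytic for $|y|>2$, so $z=0$.

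For compactly supported $V$, Bochner's formula gives
\[
\|\nabla V\|_{L^2}\le C(\|\K V\|_{L^2}+\|V\|_{L^2(N_2)}).
\]
No nonzero conformal Killing field lies in $L^4$, so the last term can be dropped by Rellich's theorem. The Lax-Milgram lemma now gives a solution $V\in L^4$ of $\delta\K V=\beta$, which is $O(|y|^{-2})$ as before. Adding a field from the first part of the proof, we arrange $\Pi\K V=c$.
\end{proof}

\section{The approximate conformal structure}\label{approx}

Write $tR_0=-\sigma\e^2$ with $\e>0$, and set
\[
\rho=\e^{9/10},\qquad \eta=\e^2/\rho^2=\e^{1/5},\qquad\ell=|\log\e|,\qquad\lambda_a^2=\e^2s_a.
\]
The gluing parameter is $p=(s,\phi)$. The $s_a=s_{\bar a}$ lie in a fixed compact subset of $(0,\infty)$, and $d(x_a,x_b)>4\rho$ for $a\ne b$. Throughout, $\e$ is small, and constants are independent of $\e$ and $p$.

Write $\psi_a^*g=\lambda_a^2(g_E+q_a)$ and $q_a^*=|y|^4\iota^*q_a$. Define $\gamma'$ by
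\[
\psi_a^*\gamma'=\lambda_a^2\big(g_E+q_a+\chi(\lambda_a|y|/\rho)\,q^*_{\bar a}\big)
\]
on $B(x_a,2\rho)$, and by $\gamma'=g$ elsewhere. The metric $\gamma=\omega^2\gamma'$ respects the identifications, so it is a smooth metric on $X$. For $h$ traceless and $\gamma$-symmetric, put $\gamma_h=\gamma(e^h\cdot,\cdot)$. This has the same volume form as $\gamma$.

\subsection{Weight function}
The set $\Omega=M\setminus\bigcup_aB(x_a,\lambda_a)$ is a fundamental domain for $X$. On $\Omega$ let $r=\min(1,\min_ad(\cdot,x_a))$. Near any $x\in X$, the metric $r(x)^{-2}\gamma$ has uniformly bounded geometry. Also $\int_Xr^{-4}\le C\ell$.

For a tensor field, $T=O(f)$ means that $|\nabla^jT|\le C_jr^{-j}f$ for all $j$. Thus $q_a=O(r^2)$ and $q_a^*=O(\e^4r^{-2})$, in the norm of $g_E$. Fix $0<\alpha<1$, and let $C^{k,\alpha}_\nu$ be the weighted H\"older space with norm
\[
\sum_{j\le k}\sup r^{j-\nu}|\nabla^jT|+\sup r^{k+\alpha-\nu}[\nabla^kT]_\alpha,
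\]
the seminorm being taken on balls of radius a small multiple of $r$. We also put
\[
[h]^2=|\nabla^2h|^2+r^{-2}|\nabla h|^2+r^{-4}|h|^2,\qquad\|h\|^2=\int_X[h]^2.
\]

There are uniformly bounded extension operators $H^1(\Omega)\to H^1(M)$: at each hole, subtract the mean over $1\le|y|\le2$, apply a fixed extension operator in $y$, and add the mean back. We have
\begin{align}\label{hardy}
\|f/r\|_{L^2(X)}\le C\|f\|_{H^1(X)},\qquad\int_\Omega[f]^2\le C\ell^2\|f\|^2_{H^2(M)}.
\end{align}
The first inequality follows by extension from Hardy's inequality on $M$. For the second, apply Hardy's inequality to $\nabla f$, and then the Poincar\'e inequality in the variable $\log d(\cdot,x_a)$, which ranges over an interval of length at most $C\ell$.

\subsection{Moving the parameters}
A small $\vv\in\mathfrak p$ determines a nearby parameter $p'$. We take $x_a'=\psi_a(b_a)$ and $\lambda_a'=e^{c_a}\lambda_a$, and let $\phi_a'$ be the parallel translate of $\phi_ae^{A_a}$. For bounded $y$,
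\[
\psi_a^{-1}\psi_a'(y)=b_a+e^{c_a+A_a}y+O(\e^2).
\]
The map $y\mapsto\zeta y+(1-\zeta)\psi_a^{-1}\psi_a'(y)$, extended by the identity, induces a diffeomorphism $\Theta:X_p\to X_{p'}$. Write $\Theta^*\gamma_{p'}=\gamma(S\cdot,S\cdot)$ with $S$ positive and symmetric. We identify traceless symmetric tensors by $h\mapsto S^{-1}hS$, so that $\Theta^*(\gamma_{p'})_h=\gamma_h(S\cdot,S\cdot)$.

All $\vv$-derivatives of $\Theta^*\gamma_{p'}$ are $O(1)$ on $N_4$ and $O(\e^4r^{-2})$ elsewhere. On $N_4$, this metric is conformal to $\Theta^*g_E+O(\e^2)$. So the traceless part of its first variation is
\begin{align}\label{kv}
k_\vv+|\vv|\,O(\e^4r^{-2}),\qquad k_\vv=-\K_{g_E}(\zeta V_a).
\end{align}
The tensor $k_\vv$ is supported in the annuli $2\le|y|\le4$.

We call a map \emph{tame} if it and each of its derivatives, in all arguments including $\vv$, are bounded by $\ell^C$, where $C$ may depend on the order of the derivative. By implicit differentiation, the solution of a tame equation is tame if the inverse of the linearization is bounded by $\ell^C$.

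\subsection{The Weyl energy}

\begin{proposition}\label{weyl}
We have $W_\gamma=O(1)$, $B_\gamma=O(\e^2\eta\,r^{-4})$, and
\[
\mathcal W[\gamma]=\mathcal W[g]-\frac{\pi^2}{3}\sum_a\lambda_a^4w_a+O(\e^4\eta^2).
\]
\end{proposition}

\begin{proof}
By conformal invariance we may work with $\gamma'$ on $\Omega$. Write $\lambda=\lambda_a$. In the normal coordinates $z=\lambda y$ we have $\gamma'=g_E+q+k$, where $q=O(r^2)$ and $k=\chi q^*_{\bar a}=O(\e^4r^{-2})$. The bound on $W$ follows.

The metrics $g_E$, $g_E+q$ and $g_E+q_{\bar a}^*$ are Bach-flat. So for $r\le\rho$ only terms containing both $q$ and $k$ remain, and $B=O(\e^4r^{-4})$. For $\rho\le r\le2\rho$, we have $B=O(\e^4r^{-6})=O(\e^2\eta r^{-4})$.

The Weyl energy density of $g_E+k$ is $|W'k|^2$ plus $r^{-4}$ times a smooth function of $(k,r\partial k,r^2\partial^2k)$ which vanishes to third order at $0$. Also $W'q=W_a+O(r)$. On $\lambda\le r\le2\rho$, the energies of $\gamma'$ and $g$ therefore differ by
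\begin{align}\label{diff}
\int|W'k|^2+2\int\langle W_a,W'k\rangle+O(\e^4\rho).
\end{align}
The region $r\ge\rho$ contributes $O(\e^4\eta^2)$ to the first integral. By inversion, the rest is the integral of $|W'q_{\bar a}|^2$ over $\lambda^2/\rho\le r\le\lambda$. Up to $O(\e^4\eta^2)$, this is the Weyl energy of the removed ball $B(x_{\bar a},\lambda)$.

For the second integral, note that up to an $O(4)$-invariant tensor,
\[
q_{\bar a}^*=\lambda^4H+O(\e^6r^{-3}),\qquad H_{ij}=-\tfrac13(W_{\bar a})_{imjn}z^mz^n|z|^{-4}.
\]
An $O(4)$-invariant metric is conformally flat, so the invariant tensor does not contribute, even after it is cut off. The remainder contributes $O(\e^5)$. Since $\langle W_a,W'k\rangle=-2(W_a)_{ikjl}\partial_k\partial_lk_{ij}$, the term $H$ contributes
\[
4\lambda^4\oint_{|z|=1}(W_a)_{ikjl}\,z^k\,\partial_lH_{ij}.
\]
On the unit sphere, $\oint z^kz^m=\frac{2\pi^2}{4}\delta_{km}$ and
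\[
\oint z^kz^lz^mz^n=\tfrac{2\pi^2}{24}(\delta_{kl}\delta_{mn}+\delta_{km}\delta_{ln}+\delta_{kn}\delta_{lm}).
\]
The Bianchi identity gives $(W_a)_{ikjl}(W_{\bar a})_{iljk}=w_a/2$. So the contribution is
\[
4\lambda^4\cdot2\pi^2\Big(-\frac13\cdot\frac14+\frac43\cdot\frac1{24}\Big)\frac32w_a=-\frac{\pi^2}3\lambda^4w_a.
\]
Summing \eqref{diff} over $a$ finishes the proof.
\end{proof}

\section{The scalar curvature equation}\label{yam}

The metric $\hat g=u^2\gamma_h$ has scalar curvature $R_0$ exactly when
\begin{align}\label{yamabe}
L_{\gamma_h}u=R_0u^3.
\end{align}
This is the Euler-Lagrange equation in $u$ of
\[
I(u,h)=\int_X\Big(uL_{\gamma_h}u-\frac{R_0}2u^4\Big)dV_\gamma=\int_X\Big(R_{\hat g}-\frac{R_0}2\Big)dV_{\hat g}.
\]
At a solution, $\mathcal B_t[\hat g]=\mathcal W[\gamma_h]+2tR_0I(u,h)$.

Fix $r_0$ smaller than half the injectivity radius of $M$. Put $d_a=d(\cdot,x_a)$ and $G_a=\chi(d_a/r_0)d_a^{-2}$, so that $\Delta_gG_a=O(r^{-2})$ on $\Omega$. Let $U=1+\sum_b\lambda_b^2G_b$ outside $N_4$, and
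\[
U=1+|y|^{-2}+\zeta\sum_{b\ne a}\lambda_b^2G_b\qquad\text{on }\psi_a\{1/2<|y|\le4\}.
\]
Then $u_0=U/\omega$ is a smooth function on $X$ with $u_0^{\pm1}=O(1)$. The interaction between necks is measured by
\[
e_a=\sum_{b\ne a}\lambda_b^2G_b(x_a),\qquad0\le e_a\le C\eta.
\]

\begin{proposition}\label{scalar}
For $\|h\|_{C^{4,\alpha}_0}\le\e^2\eta^{1/2}$, equation \eqref{yamabe} has a unique solution $u(h)$ within distance $\e$ of $u_0$ in $C^{2,\alpha}_{-1}$. It is positive, and
\begin{align}\label{usize}
\|u(h)-u_0\|_{C^{2,\alpha}_{-1}}\le\ell^C\e\eta.
\end{align}
The function $\mathcal I(h)=I(u(h),h)$ and its $L^2$-gradient $\nabla\mathcal I(h)\in C^{0,\alpha}_{-4}$ are tame. Moreover $\|\nabla\mathcal I(0)\|_{C^{0,\alpha}_{-4}}\le C\e$, and
\begin{align}\label{Iexp}
\mathcal I(0)=\frac{R_0}2\Vol(M)-24\pi^2\sum_a\lambda_a^2(1+e_a)+O(\e^2\eta^{3/2}).
\end{align}
\end{proposition}

\begin{proof}
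Let $f_0=L_\gamma u_0-R_0u_0^3=\omega^{-3}(L_{\gamma'}U-R_0U^3)$. Then $f_0=O(\e^2r^{-2})$, except on the annuli $2\le|y|\le4$, where $f_0=O(\eta\e^{-2})$. So $\|f_0\|_{C^{0,\alpha}_{-3}}\le C\e\eta$, and $g_0=u_0^2\gamma$ has scalar curvature $R_0+O(\eta r^{-2})$.

We claim that $J=L_\gamma-3R_0u_0^2:H^1\to H^{-1}$ has a uniformly bounded inverse. By conformal covariance and \eqref{hardy}, it suffices to prove this for $-6\Delta_{g_0}-2R_0$. Suppose that, along a sequence $\e\to0$, there are functions $v$ of unit $H^1$-norm whose images tend to $0$. Pass to a subsequence on which the $x_a$ converge, and on which the extensions of $v$ converge weakly in $H^1(M)$ and strongly in $L^2$. The limit is annihilated by $-6\Delta_g-2R_0$ away from finitely many points. Since points have zero capacity, it is annihilated on all of $M$, so it vanishes. Testing the equation with $v$ now gives $\|v\|_{H^1}\to0$, a contradiction.

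By \eqref{hardy},
\[
\|v/r\|_{L^2}\le C\|rJv\|_{L^2}\le C\ell^{1/2}\|Jv\|_{C^0_{-3}}.
\]
Rescaled interior Schauder estimates then bound $J^{-1}:C^{0,\alpha}_{-3}\to C^{2,\alpha}_{-1}$ by $C\ell^{1/2}$. The map $(u,h)\mapsto L_{\gamma_h}u-R_0u^3$, from $C^{2,\alpha}_{-1}\times C^{4,\alpha}_0$ to $C^{0,\alpha}_{-3}$, has uniformly bounded derivatives of each order on bounded sets. The contraction principle gives a tame solution $u(h)$ satisfying \eqref{usize}. In particular $|u-u_0|\le\ell^C\eta$, so $u>0$.

The variation of $\mathcal I$ is $-\int\langle T,\dot\gamma_h\rangle_{\gamma_h}dV_\gamma$, where
\[
T=u^2E_{\hat g}=u^2E_{\gamma_h}-2u(\nabla^2u)^\circ+4(du\otimes du)^\circ,
\]
with derivatives and traceless parts taken with respect to $\gamma_h$. This is a bounded quadratic map $C^{2,\alpha}_{-1}\to C^{0,\alpha}_{-4}$, depending smoothly on $h$. At $(u_0,0)$ it is $O(\e^2r^{-4})$, as one sees by writing $g_0=U^2\gamma'$. This proves the assertions on $\nabla\mathcal I$. The function $\mathcal I$ is tame because $\int r^{-4}\le C\ell$.

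On the segment from $u_0$ to $u(0)$, the gradient of $I$ in $u$ has $C^0_{-3}$-norm at most $\ell^C\e\eta$. Hence $\mathcal I(0)=I(u_0,0)+O(\ell^C\e^2\eta^2)$. Since $\gamma'-g=O(\e^4r^{-2})$ and $U^2-\frac12U^4=\frac12-\frac12(U^2-1)^2$, we have
\[
I(u_0,0)=\frac{R_0}2\Vol(M)-6\int_\Omega\Delta_gU-6\int_\Omega(U-1)\Delta_gU+O(\e^4\ell).
\]
By the divergence theorem, the first integral is $4\pi^2\sum_a\lambda_a^2+O(\e^4)$. In the second, the complement of the annuli $2\le|y|\le4$ contributes $O(\e^4\ell)$. On the annulus with index $a$ we have $U=1+|y|^{-2}+e_a\zeta+O(\eta^{3/2})$. Its contribution is therefore
\[
\lambda_a^2e_a\int_{\RR^4}|y|^{-2}\Delta\zeta\,dy+O(\e^2\eta^{3/2})=4\pi^2\lambda_a^2e_a+O(\e^2\eta^{3/2}).
\]
This proves \eqref{Iexp}.
\end{proof}

\section{The linearized operator}

Our unknown is a pair $\theta=(h,\kappa)$ with $\kappa\in\mathfrak k$. Norms of $\theta$ include the term $|\kappa|$. Define
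\[
D\theta=(\delta h-\zeta\kappa,\ \Pi h)\in\mathcal Y=H^1(T^*X)\oplus\mathcal Z^*.
\]
The first component fixes the gauge, and the second removes the deformations which correspond to moving $p$. Let $Q$ be the Hessian at $0$ of $\mathcal W[\gamma_h]+\frac12\|D\theta\|_{\mathcal Y}^2$. Then
\[
Q(\theta,\theta)=2\|W'h\|_{L^2}^2+\|D\theta\|_{\mathcal Y}^2+K(h,h),
\]
where each term of $K$ contains a factor $W_\gamma=O(1)$. By \eqref{hardy},
\begin{align}\label{Kest}
\begin{split}
|K(h,h)|&\le C\int\big(|h||\nabla^2h|+|\nabla h|^2+r^{-2}|h|^2\big)\\
&\le C\|r[h]\|_{L^2}\|h\|_{H^1}.
\end{split}
\end{align}
Put
\[
\|\theta\|_*^2=2\|W'h\|_{L^2}^2+\|D\theta\|_{\mathcal Y}^2+\|h\|_{L^2}^2+|\kappa|^2.
\]
Then $\|\mathcal Dh\|_{L^2}\le C\|\theta\|_*\le C\|\theta\|$.

\begin{lemma}\label{korn}
We have $\|\theta\|\le C\ell\|\theta\|_*$. Moreover, there is $h_1\in H^2(M)$ with
\begin{align}\label{h1}
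\|h_1\|_{H^2(M)}\le C\|\theta\|_*,\qquad\|r[h-h_1]\|_{L^2(\Omega)}\le C\e\ell\|\theta\|_*.
\end{align}
\end{lemma}

\begin{proof}
On the support of $\zeta$ we have $\gamma-g=O(\e^2)$. Identifying the traceless symmetric tensors of the two metrics as in Section \ref{approx}, we view $\zeta h$ as a tensor on $M$. The operator $\mathcal D_g$ has a left parametrix $P$ of order $-2$, so that $1-P\mathcal D_g$ is smoothing. Put
\[
h_2=P\big([\mathcal D_g,\zeta]h\big),\qquad h_1=\zeta h-h_2,\qquad n=\|h\|_{H^1(N_6,g_N)}.
\]
Then
\begin{align}\label{h1a}
\|h_1\|_{H^2(M)}\le C(\|\theta\|_*+\e^2\|\theta\|).
\end{align}
The commutator term is supported in $N_4$, and its $L^1(M)$-norm is at most $C\e^2n$. The $j$-th derivatives of the kernel of $P$ are bounded by $C_jd^{-2-j}$. Hence
\begin{align}\label{h2}
h_2=O(n\e^2r^{-2})\qquad\text{on }\Omega\setminus N_5.
\end{align}
On $N_5$ we use the interior estimate $\|h\|_{H^2(N_5,g_N)}\le C(\|\theta\|_*+n)$. Combining these bounds with \eqref{hardy}, and absorbing the term $C\ell\e^2\|\theta\|$, we obtain
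\begin{align}\label{pre}
\|\theta\|\le C(\ell\|\theta\|_*+n).
\end{align}

We claim that $n\le C\ell\|\theta\|_*$. Otherwise there is a sequence $\e\to0$ with $n=1$ and $\ell\|\theta\|_*\to0$. By \eqref{pre}, a subsequence of the $h$ converges weakly in $H^2_{loc}(N)$ and strongly in $H^1(N_6)$ to some $z\ne0$. The $L^2$-norm of $\mathcal Dh$ is scale invariant, so $\mathcal Dz=0$. Also $\Pi z=0$. By \eqref{hardy} and \eqref{h1a}, $\int_\Omega[h_1]^2\to0$, so \eqref{h2} gives $z=O(|y|^{-2})$. Thus $\delta z$ is parallel and decays, and so it vanishes. Then $z\in\mathcal Z$, contradicting Lemma \ref{neck}.

The claim, \eqref{pre} and \eqref{h1a} give the first two inequalities. For the last, use \eqref{h2} outside $N_5$, and $r\le C\e$ on $N_5$.
\end{proof}

\begin{proposition}\label{inverse}
The operator $\mathcal L:C^{4,\alpha}_0\oplus\mathfrak k\to C^{0,\alpha}_{-4}\oplus\mathfrak k$ which represents $Q$ in the $L^2$ inner product is invertible, with $\|\mathcal L^{-1}\|\le\ell^C$.
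\end{proposition}

\begin{proof}
We first show that
\begin{align}\label{infsup}
\|\theta\|_*\le C\sup\{Q(\theta,\theta'):\|\theta'\|_*\le1\}.
\end{align}
Suppose that, along a sequence $\e\to0$, we have $\|\theta\|_*=1$ and the supremum tends to $0$. We may assume that the $x_a$ converge to points of a finite set $\Sigma$, that $\kappa\to\kappa_\infty$, and that $h_1\to h_\infty$ weakly in $H^2(M)$. By \eqref{h1}, $h\to h_\infty$ weakly in $H^2_{loc}(M\setminus\Sigma)$. Test with $(h',\kappa')$, where $h'$ vanishes near $\Sigma$. The $H^1$-norm of $\zeta\kappa'$ on a small neighborhood of $\Sigma$ is small, so in the limit
\begin{align}\label{limit}
\mathcal W_g''(h_\infty,h')+\langle\delta h_\infty-\kappa_\infty,\delta h'-\kappa'\rangle_{H^1(M)}=0.
\end{align}
Tensors vanishing near a finite set are dense in $H^2$ in dimension four. So \eqref{limit} holds for all $h'$.

Take $h'=\K V$. The first term vanishes, by the diffeomorphism and conformal invariance of $\mathcal W$. Every smooth $1$-form can be written as $\delta\K V-\kappa'$, so $\delta h_\infty=\kappa_\infty$. But $\delta h_\infty$ is $L^2$-orthogonal to $\mathfrak k$, so both sides vanish. Now $h_\infty$ is transverse-traceless and solves the linearized Bach equation. It is smooth by ellipticity, and zero by rigidity.

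It follows from \eqref{h1} that $\|h\|_{H^1}\to0$, while $\|r[h]\|_{L^2}$ stays bounded. By \eqref{Kest},
\[
1=Q(\theta,\theta)-K(h,h)+\|h\|^2_{L^2}+|\kappa|^2\to0.
\]
This contradiction proves \eqref{infsup}.

We have $Q(\theta,\theta')\le C\ell^{1/2}\|\mathcal L\theta\|_{C^0_{-4}}\|\theta'\|$. So Lemma \ref{korn} and \eqref{infsup} give $\|\theta\|\le C\ell^{5/2}\|\mathcal L\theta\|_{C^0_{-4}}$. The operator $\mathcal L$ is a self-adjoint elliptic operator of order four, with uniformly controlled coefficients at scale $r$, plus finite rank terms whose $C^{0,\alpha}_{-4}$-norm is at most $C\|\theta\|$. It therefore has index zero, and rescaled Schauder estimates finish the proof.
\end{proof}

\section{Lyapunov-Schmidt reduction}\label{LS}

Consider the functional
\begin{align*}
\Psi(p,\theta)&=\mathcal B_t[u(h)^2\gamma_h]+\tfrac12\|D\theta\|_{\mathcal Y}^2\\
&=\mathcal W[\gamma_h]+2tR_0\mathcal I(h)+\tfrac12\|D\theta\|^2_{\mathcal Y}.
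\end{align*}

\begin{proposition}\label{reduce}
For each $p$, the function $\Psi(p,\cdot)$ has a unique critical point $\theta(p)$ with $\|\theta\|_{C^{4,\alpha}_0}\le\e^2\eta^{1/2}$. It satisfies $\|\theta(p)\|_{C^{4,\alpha}_0}\le\ell^C\e^2\eta$, and the corresponding metric $\hat g$ is smooth. The function $F(p)=\Psi(p,\theta(p))$ is smooth and tame, and
\begin{align}\label{F}
F(p)=\mathcal W[\gamma]+2tR_0\mathcal I(0)+O(\ell^C\e^4\eta^2).
\end{align}
\end{proposition}

\begin{proof}
The gradient $\nabla_\theta\Psi$ is a tame map into $C^{0,\alpha}_{-4}\oplus\mathfrak k$. By Propositions \ref{weyl} and \ref{scalar}, its value at $0$ has norm at most $C\e^2\eta$, and its derivative at $0$ differs from $\mathcal L$ by at most $\ell^C\e^2$. Proposition \ref{inverse} and the contraction principle give $\theta(p)$, its bound, and tameness. Smoothness of $\hat g$ follows by applying elliptic regularity alternately to $u$ and $h$. On the segment from $0$ to $\theta(p)$, the gradient has norm at most $\ell^C\e^2\eta$. This gives \eqref{F}.
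\end{proof}

We must show that $D\theta$ vanishes at a critical point of $F$. The next lemma says that diffeomorphisms and changes of $p$ together account for all of $\mathcal Y$. For a vector field on $X$, put $\|V\|_{3}^2=\sum_{j\le3}\int r^{2j-6}|\nabla^jV|^2$.

\begin{lemma}\label{onto}
For every unit vector $\xi\in\mathcal Y$ there are $V$, $\vv\in\mathfrak p$ and $\kappa'\in\mathfrak k$ with
\[
\|D(\K V+k_\vv,\kappa')-\xi\|_{\mathcal Y}\le\tfrac12,\qquad\|V\|_3+|\vv|\le C\e^{-1}.
\]
\end{lemma}

\begin{proof}
Write $\xi=(\beta,c)$. By \eqref{hardy}, $\|\zeta\beta\|_{H^1(M)}\le C$. We can therefore solve
\[
\delta_g\K_gV^M=\zeta\beta+\kappa',\qquad\|V^M\|_{H^3(M)}+|\kappa'|\le C.
\]
Since $V^M$ is bounded, \eqref{hardy} gives $\|\zeta V^M\|_3\le C\e^{-1}$. Let $b_a$ be the mean of the $y$-components of $V^M$ over the annulus $2\le|y|\le4$ with index $a$. These constant fields form an element $\vv_1\in\mathfrak p$ with $|\vv_1|\le C\e^{-1}$. Apply \eqref{hardy} to $\nabla V^M$, and then the Poincar\'e inequality. This shows that the $H^3$-norm of $V^M-b_a$ on the annulus, in the coordinates $y$, is at most $C\ell$.

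Put $k_1=\K(\zeta V^M)+k_{\vv_1}$. In computing $D(k_1,\kappa')$ we may replace $\gamma$ by $g$, and on the annuli by the flat metric, with an error of at most $C\e^2\cdot\e^{-1}$. Hence $\xi-D(k_1,\kappa')$ is within $C\e$ of $(\beta_1,c_1)$, where
\[
\beta_1=(1-\zeta^2)\beta-[\delta\K,\zeta](V^M-b_a),\qquad c_1=c-\Pi\K\big(\zeta(V^M-b_a)\big),
\]
and the operators are those of $g_N$. The form $\beta_1$ is supported in $N_4$, and $\|\beta_1\|_{H^1(N)}+|c_1|\le C\ell$.

Let $V^N$ be the field given by Lemma \ref{neck} for $(\beta_1,c_1)$, asymptotic to $\vv_2=(V_a)$. Then $V'=V^N-\zeta V_a$ is $O(\ell|y|^{-2})$ outside $N_5$, and $\K V^N=\K V'-k_{\vv_2}$ on $N$. On $X$ put
\[
k_2=\K\big(\chi(r/\rho)V'\big)-k_{\vv_2}.
\]
Then $D(k_2,0)$ differs from $(\beta_1,c_1)$ by at most $C\ell(\eta^{3/2}+\rho^2)$. The first error comes from the cutoff, and the second from the change of metric. So we may take $V=\zeta V^M+\chi(r/\rho)V'$ and $\vv=\vv_1-\vv_2$.
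\end{proof}

\begin{proposition}\label{crit}
If $dF(p)=0$, then the metric $\hat g$ determined by $\theta(p)$ is $B^t$-flat.
\end{proposition}

\begin{proof}
Put $\theta=\theta(p)=(h,\kappa)$ and $\xi=D\theta$. Note that $\|\xi\|_{\mathcal Y}\le C\|\theta\|\le C\e^2$. By \eqref{Bt}, $B^t(\hat g)$ is traceless. So a variation $k$ of $\gamma_h$ changes $\mathcal B_t[\hat g]$ by
\[
\Phi(k)=\int\langle B^t(\hat g),u^2k\rangle_{\hat g}\,dV_{\hat g},
\]
whatever the variation of $u$. Let $k^\sharp$ be the variation of $h$ which induces $k$ modulo multiples of $\gamma_h$. The bundle map $k\mapsto k^\sharp$ differs from the traceless projection by at most $C\e^2$ in $C^4_0$. Criticality in $\theta$ says that
\begin{align}\label{Phi}
\Phi(k)=-\langle\xi,D(k^\sharp,\kappa')\rangle_{\mathcal Y}\qquad\text{for all }k\text{ and }\kappa'.
\end{align}

Since $B^t(\hat g)$ is also divergence-free, $\Phi$ vanishes on the Lie derivative of $\gamma_h$ along any $V$. So \eqref{Phi} gives
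\begin{align}\label{one}
|\langle\xi,D(\K V,\kappa')\rangle_{\mathcal Y}|\le C\e^2\|V\|_3\|\xi\|_{\mathcal Y}.
\end{align}

Since $dF(p)=0$, the derivative of $\Psi$ in any direction $\vv$, with $\theta$ held fixed, vanishes. The derivative of $\frac12\|D\theta\|^2_{\mathcal Y}$, including that of the norm, is at most $C|\vv|\|\theta\|\|\xi\|_{\mathcal Y}$ in absolute value. The derivative of the other term is $\Phi(k)$, where $\|k^\sharp-k_\vv\|\le C\e^2|\vv|$ by \eqref{kv}. Using \eqref{Phi} again,
\begin{align}\label{two}
|\langle\xi,D(k_\vv,0)\rangle_{\mathcal Y}|\le C\e^2|\vv|\|\xi\|_{\mathcal Y}.
\end{align}
If $\xi\neq0$, apply Lemma \ref{onto} to $\xi/\|\xi\|_{\mathcal Y}$. Adding \eqref{one} and \eqref{two} gives $\frac12\le C\e$, which is false for small $\e$. So $\xi=0$, and then $B^t(\hat g)=0$ by \eqref{Phi}.
\end{proof}

\section{Completion of proofs}

\begin{proof}[Proof of Theorem \ref{general}]
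Put $f=3\sigma\pi^{-2}\e^{-4}(F-\mathcal B_t[g])$. By Proposition \ref{weyl}, \eqref{Iexp} and \eqref{F},
\begin{align}\label{f}
f=f_0+144\sum_as_ae_a+O(\eta^{3/2}),\qquad f_0=\sum_a(144s_a-\sigma w_as_a^2).
\end{align}
We let $s$ range over the cube $36/\mu_a\le s_a\le288/\mu_a$, and $\phi$ over the compact set
\[
\mathcal C=\{\phi:\ \sigma w_a\ge\mu_a/2\text{ for all }a,\quad d(x_a,x_b)\ge5\rho\text{ for }a\ne b\}.
\]
We will maximize in $s$ and then minimize in $\phi$.

The first step needs derivative estimates. We have $|f-f_0|\le C\eta$, and by tameness the $C^{50}$-norm of $f-f_0$ in $s$ is at most $\e^{-4}\ell^C$. Interpolation on the cube gives, uniformly in $\phi$,
\begin{align}\label{interp}
\|f-f_0\|_{C^2_s}\le C\eta^{24/25}(\e^{-4}\ell^C)^{1/25}\le\ell^C\e^{4/125}\to0.
\end{align}
The function $f_0$ is uniformly concave in $s$. Its maximum is at $s_a=72/(\sigma w_a)$, which stays away from the boundary of the cube. So $f(\cdot,\phi)$ has a unique maximum point $s(\phi)$, which is interior and nondegenerate, with $s_a(\phi)=72/(\sigma w_a)+o(1)$. Hence $\bar f(\phi)=f(s(\phi),\phi)$ is smooth.

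Let $\Lambda(\phi)=\e^2\sum_{a\ne b}G_b(x_a)\ge0$. By \eqref{f}, for some $c>0$,
\[
c\Lambda-C\eta^{3/2}\le\bar f-\sum_a\frac{72^2}{\sigma w_a}\le C\Lambda+C\eta^{3/2}.
\]
Put $f_*=\sum_a72^2/\mu_a$. On the boundary of $\mathcal C$, either some $\sigma w_a$ equals $\mu_a/2$, or $\Lambda\ge\eta/25$. In both cases $\bar f\ge f_*+c'\eta$, with $c'>0$.

Different orbits of the involution involve different frames, so all the $\sigma w_a$ can be maximized at once. Move such a maximizer by $O(\e^{1/2})$ so that its base points are at least $\e^{1/2}$ apart. This gives a point of $\mathcal C$ at which
\[
\bar f\le f_*+C(\e^{1/2}+\e+\eta^{3/2})\le f_*+C\eta^{3/2}.
\]
So $\bar f$ attains its minimum at an interior point $\phi$, and there $\sigma w_a=\mu_a+o(1)$. Then $(s(\phi),\phi)$ is a critical point of $F$, and Proposition \ref{crit} gives a $B^t$-flat metric.

The convergence on the necks follows from \eqref{usize}. The limit is scalar-flat and conformally flat but not flat, so its traceless Ricci tensor is nonzero. Thus $\hat g$ is not Einstein.
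\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Scale the factors to a common scalar curvature, and let $M$ be their disjoint union. The space of algebraic Weyl tensors is the sum $\mathbb W^+\oplus\mathbb W^-$ of two inequivalent nontrivial irreducible representations of $SO(4)$, which are exchanged by reflections. If $a\ne\bar a$, then $w_a$ has mean zero under rotation of $\phi_a$. So $w_a$ takes both signs, provided that the spans of $W(\mathcal F_a)$ and $W(\mathcal F_{\bar a})$ have an irreducible summand in common.

Suppose that all factors are oriented, and let $I^\pm=\{i:W^\pm(g_i)\not\equiv0\}$. By (W), these sets are nonempty and cover $\{1,\dots,n\}$. So the graph which joins each $i\in I^+$ to each $j\in I^-$ is connected. Choose a spanning tree and $k$ further edges, with repetitions allowed. For an edge $(i,j)$, let $\mathcal F_a$ consist of the positive frames of $M_i$, and $\mathcal F_{\bar a}$ of the negative frames of $M_j$. Both spans contain $\mathbb W^+$. Since $\iota$ reverses orientation, $X$ is the required oriented connected sum.

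If some factor is non-orientable, its frame bundle is connected and its span is $\mathbb W^+\oplus\mathbb W^-$. We join every other factor to it, and repeat one edge $k$ more times.

In either case, Theorem \ref{general} applies with both signs of $\sigma$. By \eqref{Bt}, $B=2tR_0E$ is not identically zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos} and Corollary \ref{cor}]
The only conformally flat positive Einstein four-manifolds are $S^4$ and $\RP^4$. Discard the spheres. If at most one factor remains, the sum is Einstein. If all factors are $\RP^4$, the sum has a conformally flat metric of positive scalar curvature \cite{Kob}. If all factors are oriented and self-dual, or all anti-self-dual, they are copies of $\CP^2$ with the same orientation by Hitchin's theorem \cite[Theorem 13.30]{Bes}. The sum then has a half conformally flat metric of positive scalar curvature \cite{LeB}. In these two cases a Yamabe metric in the conformal class is $B^0$-flat.

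In the remaining cases, Theorem \ref{main} applies if there is no factor $\RP^4$. If there is one, the sum does not depend on the orientations of the other factors. If there are at least two other factors, we may therefore assume that they satisfy (W), and join them as above. For each $\RP^4$ we add an index $a=\bar a$. For such an index $w_a=|W_a|^2\not\equiv0$, so Theorem \ref{general} applies with $\sigma=1$. This proves Theorem \ref{pos}.

The first assertion of the corollary is a case of Theorem \ref{main}. By the theorems of Lichnerowicz, Donaldson and Freedman, a closed simply-connected four-manifold of positive scalar curvature is homeomorphic to $S^4$ or to a connected sum of copies of $\CP^2$, $\overline{\CP}^2$ and $S^2\times S^2$. So the second assertion follows from Theorem \ref{pos}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bubble}]
Let $M=Z\sqcup Y$, with one index $a$ on $Z$ and its partner $\bar a$ on $Y$. Put $R_0=R(g_Z)$ and $\lambda^2=\e^2s$. Now $\e$ is a free small parameter, and $t$ varies near $t_0$. Section \ref{approx} and Lemmas \ref{neck}, \ref{korn} and \ref{onto} use only that each component is Einstein. We need a new conformal factor, and we must include $\mathcal I$ in the linear theory.

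\emph{The conformal factor.} Since $g_Y$ is Einstein, $L(d_{\bar a}^{-2})=O(1)$ near $x_{\bar a}$. So the Green's function with pole $x_{\bar a}$ satisfies $G=d_{\bar a}^{-2}+O(1)$. Define $\varphi$ by
\[
1+\varphi(y)=|y|^{-2}\lambda^2G(\psi_{\bar a}(\iota y)).
\]
Put $U=\lambda^2G$ on $Y$ and $U=1+\chi(r/\rho)\varphi$ on $Z$. Again $u_0=U/\omega$ is smooth on $X$, and we put $g_0=u_0^2\gamma$.

Use the coordinates $z=\lambda y$ from $Z$ on the whole neck $\lambda^2/(2\rho)\le|z|\le2\rho$. There,
\[
g_0=(1+\chi\varphi)^2(g_E+\tilde\chi q_a+\chi q_{\bar a}^*),
\]
where $\chi$ and $\tilde\chi$ cut off at the outer and inner ends. The metric
\[
(1+\varphi)^2(g_E+q^*_{\bar a})=g_E+k
\]
is $\lambda^4G^2g_Y$. It is scalar-flat, has mass $\lambda^4m$, and $k=O(\e^4|z|^{-2})$. Hence $R(g_0)-R_0$ is $O(\e^4|z|^{-2})$ where both cutoffs equal $1$. On the outer annulus it is
\[
\partial_i\partial_j(\chi k_{ij})-\Delta(\chi k_{ii})+O(\e^4\rho^{-2}).
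\]
On the inner annulus and the rest of $Y$ it is $O(1)$, and this region has $g_0$-volume $O(\e^4\eta^2)$. Also $\Vol(g_0)=\Vol(Z)+O(\e^4\eta^2)$. The divergence theorem on the outer annulus now gives
\begin{align}\label{Ibub}
I(u_0,0)=\frac{R_0}{2}\Vol(Z)-2\pi^2m\lambda^4+O(\e^4\eta^2).
\end{align}

On $Y$, the function $u_0$ is comparable to $\e^2r^{-2}$, and $|z|=\lambda^2/r$. The same description of $g_0$ therefore gives
\[
\|L_\gamma u_0-R_0u_0^3\|_{C^{0,\alpha}_{-3}}\le C\e^3,\qquad u_0^2E(g_0)=O(\e^4r^{-4}).
\]
The operator $J$ is again uniformly invertible on $H^1$. To see this, conjugate it by the conformal factor of Section \ref{yam} and argue as there. The limit operators are $-6\Delta-2R_0$ on $Z$ and $L_{g_Y}$ on $Y$, and both are invertible. For $\|h\|_{C^{4,\alpha}_0}\le\e^2\eta^{1/2}$, the proof of Proposition \ref{scalar} then gives a tame solution of \eqref{yamabe} with
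\[
\|u(h)-u_0\|_{C^{2,\alpha}_{-1}}\le\ell^C\big(\e^3+\|h\|_{C^{4,\alpha}_0}\big).
\]
So $u/u_0\to1$ uniformly, $\|\nabla\mathcal I(0)\|_{C^{0,\alpha}_{-4}}\le\ell^C\e^3$, and \eqref{Ibub} also holds for $\mathcal I(0)$.

\emph{The linear theory.} Replace $Q$ by $Q+2tR_0\mathcal I''(0)$. Here
\[
\mathcal I''(0)(h,h')=I_{hh}(h,h')+I_{uh}(\dot u,h'),\qquad I_{uu}(\dot u,\cdot)=-I_{uh}(\cdot,h).
\]
After one integration by parts, \eqref{hardy} shows that these second derivatives of $I$ are uniformly bounded forms on $H^1$. The form $I_{uu}$ is uniformly invertible. So the new term satisfies \eqref{Kest}, and it passes to weak limits when $h'$ is supported away from $\Sigma$.

In the limit, $u=1$ on $Z$ and $u=0$ on $Y$. Thus \eqref{limit} is unchanged on $Y$. On $Z$, $\mathcal W''$ is replaced by the Hessian of $\mathcal B_t$ on metrics of scalar curvature $R_0$. This Hessian annihilates $\K V$ by diffeomorphism invariance. For transverse-traceless $h$ we have $\dot u=0$, and the Hessian is given by the linearization of $B^t$. So the contradiction argument, applied to sequences $(\e,t)\to(0,t_0)$, proves \eqref{infsup} for small $\e$ and $|t-t_0|$.

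The new term in $\mathcal L$ maps $C^{2,\alpha}_0$ to $C^{0,\alpha}_{-4}$ with norm at most $\ell^C$. It is therefore compact on $C^{4,\alpha}_0$, and interpolation absorbs it in the Schauder estimate at the cost of a power of $\ell$. So Proposition \ref{inverse} holds for the full Hessian of $\Psi$. Propositions \ref{reduce} and \ref{crit} follow as before, with $F$ tame in $t$ as well.

\emph{The reduced problem.} By Proposition \ref{weyl} and \eqref{Ibub},
\[
f:=\frac{\mathcal W[g]+tR_0^2\Vol(Z)-F}{4\pi^2R_0\e^4}-t=s^2m(t-\tau)-t+O(\eta).
\]
As in \eqref{interp}, the error tends to $0$ in $C^2$ in the variables $(s,t)$. The main term has a nondegenerate critical point at $(s,t)=(m^{-1/2},\tau)$, with value $-\tau$. Fix a small $c>0$. For frames with $|\tau-t_0|\le c$ and small $\e$, the function $f$ has a unique critical point in $(s,t)$ near this one. It depends smoothly on the frames, and the critical value is $-\tau+o(1)$.

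Since $t_0$ is an extreme value of $\tau$, this critical value has an extremum in the region $|\tau-t_0|<c$. There $F$ is critical in $(s,\phi)$, for a value of $t$ with $|t-t_0|<2c$. Proposition \ref{crit} gives a $B^t$-flat metric $\hat g$. Along a subsequence $\e\to0$, the metrics $\lambda^{-4}\hat g$ converge in $C^2$ away from the pole to a metric $G^2g_Y$. This is asymptotically flat and not flat, so it is not Ricci-flat, by Bishop's inequality. Hence $\hat g$ is not Einstein for small $\e$.
\end{proof}

\end{document}
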